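\documentclass{article}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\E}{\mathbb E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\LL}{\mathcal L}
\newcommand{\ep}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\WF}{\mathrm{WF}_{\!A}}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\SO}{SO}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corol}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{rem}[thm]{Remark}

\title{Restoration of Rotational Symmetry by Arbitrarily Weak Disorder and a Unique Continuation Theorem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
This paper has two aims. We first prove a unique continuation theorem for sums indexed by set partitions. For particles with a hard core in an analytic random potential, it shows that the averaged truncated correlation functions determine the averaged full ones.

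We then apply it to hard discs and general finite-range hard-core systems in the plane, placed in an arbitrarily weak analytic Gaussian potential. At every activity and temperature, the spatial average of every local observable has a deterministic limit which does not depend on the boundary condition. For isotropic models this limit is rotation invariant. Thus there is no orientational long-range order, and no local observable undergoes a first-order transition. The Aizenman--Wehr theorem gives such a conclusion only for the observable coupled to the disorder, which here is the density.
\end{abstract}

\section{Introduction}

A crystal singles out positions and directions, although the forces between its molecules do not. In the plane the two symmetries behave differently. Translational symmetry is preserved under very general assumptions, see Richthammer \cite{Ri}. Rotational symmetry is expected to be broken at low temperature or high density; for hard discs this is seen in simulations \cite{BK}. Merkl and Rolles \cite{MR} proved the breaking for a model without defects, and Heydenreich, Merkl and Rolles \cite{HMR} for a model with simple ones. Aumann \cite{Au} admitted almost all defects, dislocations included, at the price of a surface tension growing with the box. In three dimensions, order in the presence of dislocations is known for linearised models \cite{BCHMR,GT}.

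In these works the defects are in thermal equilibrium with the crystal. A crystal on a substrate also meets frozen defects, since no substrate is perfect. Weak pinning of this kind was predicted to destroy positional order by Larkin \cite{La} and by Imry and Ma \cite{IM}. Its effect on the orientation is less clear, because a weakly strained crystal cannot turn its axes without creating dislocations. The question has been debated in physics \cite{Ch,To}. Simulations and renormalisation arguments suggest that in the plane dislocations always appear \cite{ZLF,LG}.

We prove that in the plane an arbitrarily weak random potential restores the rotational symmetry. The particles have a hard core and an otherwise almost arbitrary interaction of finite range, which may contain many-body terms. There is no reference lattice and no restriction on the defects. No parameter has to be small or large.

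More precisely, let $V$ be a centred Gaussian field, for instance with covariance $\lambda^2e^{-|x-y|^2}$ for any $\lambda>0$. Let $\mu^\omega_{D_r}$ be the Gibbs measure in the disc $D_r$ with external potential $V$ and boundary condition $\omega$. We show (Theorem~\ref{thm:main}) that there is one non-random law $\nu$ on configurations such that, for every bounded local observable $f$ and every $\ep>0$,
$$
\sup_\omega\;\mu^\omega_{D_r}\bigg(\Big|\frac1{|D_r|}\int_{D_r}f(\eta-x)\,dx-\nu(f)\Big|>\ep\bigg)\;\le\;e^{-cr^2}
$$
for large $r$, except for a set of potentials of probability at most $e^{-cr^2}$. If the model is isotropic, so is $\nu$. Hence the bond-orientational order parameters vanish in every Gibbs state.

The closest earlier result is the theorem of Aizenman and Wehr \cite{AW}, made quantitative by Dario, Harel and Peled \cite{DHP}. It says that a two-dimensional spin system has no discontinuity in the observable \emph{to which the disorder is coupled}. Recently the Imry--Ma phenomenon was also proved for the hard-core model on $\Z^2$ \cite{ACHP} and for lattice Widom--Rowlinson models \cite{JKK}, whose order parameters are linear in the occupation variables. A random potential couples only to the density, whereas orientation is a property of two or more particles. As far as we know, the absence of orientational order under a random potential has not been proved for any such particle system.

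The obstacle is that the limit states in the Aizenman--Wehr argument may be random even when the disorder is fixed. To exclude this is a problem of the same type as the uniqueness conjecture in \cite{DHP}. The argument therefore controls only averaged free energies. Their derivatives are averaged truncated correlation functions, such as $\E\rho(x,y)-\E[\rho(x)\rho(y)]$, while the orientation of the bonds is read off from the first term alone. We separate the terms by analysis. The first one vanishes for $|x-y|<1$ because of the hard core, and we show that the second one is real analytic. So their difference determines both. For more than two points, the separation is achieved by our second result (Theorem~\ref{thm:uc}), which rests on H\"ormander's microlocal form of Holmgren's theorem.

The main result has limits. We do not prove that the Gibbs measure is unique, only that all Gibbs measures have the same macroscopic statistics. We obtain no bound on the size of the ordered domains. The hard core and the analyticity of $V$ are essential for our proof. Finally, we do not decide whether the symmetry is broken when $V=0$.

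Section~\ref{sec:uc} contains the unique continuation theorem. In Section~\ref{sec:sym} we define the models, prove the main result, and close with two examples.

\section{A Unique Continuation Theorem}\label{sec:uc}

\subsection{Statement of the Theorem}

Let $d,N\ge1$ and write $X=(x_1,\dots,x_N)\in(\R^d)^N$. For $B\subseteq\{1,\dots,N\}$ and a unit vector $e\in\R^d$, let
$$\del_{B,e}:=\sum_{p\in B}e\cdot\nabla_{x_p}\,.$$
This operator generates the joint translation of the points in $B$. For a partition $\pi$ of $\{1,\dots,N\}$, let $\A_\pi$ be the vector space of all $m\in L^\infty((\R^d)^N)$ with the following two properties.
\begin{itemize}
\item[(A1)] If $p\ne q$ lie in the same block of $\pi$, then $m=0$ almost everywhere on $\{|x_p-x_q|<1\}$.
\item[(A2)] There is $C$ such that $\|\del_{B,e}^{\,j}m\|_\infty\le C^{j+1}j!$ for all blocks $B\in\pi$, all $e$ and all $j\ge0$.
\end{itemize}
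Derivatives are taken in the sense of distributions. No regularity is assumed in the relative positions within a block.

\begin{thm}\label{thm:uc}
Let $m_\pi\in\A_\pi$ for every partition $\pi$ of $\{1,\dots,N\}$. If $\sum_\pi m_\pi=0$, then $m_\pi=0$ for every $\pi$.
\end{thm}

\begin{rem}
Neither property can be omitted, even for $N=2$. Without (A1) one could take two opposite constants. Without (A2) one could take $\pm1_{\{|x_1-x_2|>1\}}$.
\end{rem}

\subsection{Proof of the Theorem}

We recall the analytic wave front set $\WF(m)$ of a distribution $m$ on $\R^n$, see \cite[Definition~8.4.3]{Ho}. A pair $(X,\xi)$ with $\xi\neq0$ lies outside $\WF(m)$ if there is a bounded sequence of compactly supported distributions $m_j$, all equal to $m$ on a fixed neighbourhood of $X$, such that
$$|\widehat{m_j}(\zeta)|\le C\big(C(j+1)/|\zeta|\big)^j,\qquad j\ge1,$$
for $\zeta$ in a fixed conic neighbourhood of $\xi$. The wave front set of a finite sum is contained in the union of the wave front sets of the summands. We use the following result.

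\begin{thm}[H\"ormander, {\cite[Theorem~8.5.6]{Ho}}]\label{thm:hor}
Let $g$ be a real-valued real analytic function whose restriction to $\supp m$ attains its maximum at $X\in\supp m$. If $\nabla g(X)\ne0$, then $(X,\pm\nabla g(X))\in\WF(m)$.
\end{thm}

We first draw two consequences from (A2). For $\xi=(\xi_1,\dots,\xi_N)\in(\R^d)^N$ put $\xi(B):=\sum_{p\in B}\xi_p$.

\begin{lem}\label{lem:wf}
Let $m\in\A_\pi$ and $B\in\pi$.
\begin{itemize}
\item[(a)] The support of $m$ is invariant under joint translations of the points in $B$.
\item[(b)] If $\xi(B)\ne0$, then $(X,\xi)\notin\WF(m)$ for all $X$.
\end{itemize}
\end{lem}
\begin{proof}
Let $v\in(\R^d)^N$ be the direction of $\del_{B,e}$. Suppose that $m$ vanishes on an open set $O$, and let $\chi\in C_c^\infty(O)$. By (A2), the function $s\mapsto\int m(X)\chi(X-sv)\,dX$ is real analytic on $\R$. It vanishes near $0$, hence everywhere. So $m$ vanishes on $O+sv$ for all $s$, which proves (a).

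For (b) choose $e$ with $\xi\cdot v=\xi(B)\cdot e\ne0$. By \cite[Theorem~1.4.2]{Ho} there are cut-off functions $\chi_j$, supported in a fixed ball and equal to $1$ on a fixed neighbourhood of $X$, with $|\del^\alpha\chi_j|\le(Cj)^{|\alpha|}$ for $|\alpha|\le j$. Leibniz' rule and (A2) give
$$|\zeta\cdot v|^j\,|\widehat{\chi_jm}(\zeta)|\le\|\del_{B,e}^{\,j}(\chi_jm)\|_1\le C'(C'j)^j .$$
Since $|\zeta\cdot v|\ge c|\zeta|$ on a conic neighbourhood of $\xi$, the claim follows.
\end{proof}

The idea is now to find a boundary point of the support of one summand, together with a normal direction in which no other summand is singular.

\begin{proof}[Proof of Theorem~\ref{thm:uc}]
Assume that $F:=\supp m_\sigma$ is not empty for some partition $\sigma$. We call the smallest element of each block of $\sigma$ its root, and write $r(p)$ for the root of the block of $p$. Let $F_0$ be the set of $X\in F$ with $x_r=0$ for all roots $r$. By Lemma~\ref{lem:wf}(a), $F_0$ is not empty.

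If all blocks of $\sigma$ are singletons, then $0\in F$. But all other $m_\pi$ vanish near $0$ by (A1), so $m_\sigma$ does too. This is a contradiction. Hence the set $P$ of non-roots is not empty.

Fix $X^0\in F_0$ and put $K:=1+\sum_p|x^0_p|^2$. Define weights by $w_1:=1$ and $w_{p+1}:=w_p^2/(4N^2K)$, and let
$$g(X):=\sum_{p\in P}w_p\,|x_p-x_{r(p)}|^2 .$$
On the closed set $F_0$ the function $g$ tends to infinity with $|X|$, so it has a minimiser $X^*$ there. By Lemma~\ref{lem:wf}(a), $X^*$ minimises $g$ on all of $F$. We have $g(X^*)\le K$, and $|x^*_p|\ge1$ for $p\in P$ by (A1).

Let $\xi:=\nabla g(X^*)$. For every $B\subseteq\{1,\dots,N\}$,
$$\xi(B)=2\sum_{p\in P}\big(1_B(p)-1_B(r(p))\big)\,w_p\,x^*_p .$$
Suppose that $B$ is not a union of blocks of $\sigma$. Then some bracket is non-zero; let $p$ be the first such index. Its summand has length at least $w_p$. For $q\in P$ with $q>p$ we have
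$$w_q|x_q^*|\le\sqrt{w_q\,g(X^*)}\le\sqrt{w_{p+1}K}=\frac{w_p}{2N}\,.$$
Therefore $\xi(B)\ne0$. Taking $B=\{p\}$ with $p\in P$ shows in particular that $\xi\ne0$. Theorem~\ref{thm:hor}, applied to $-g$, yields $(X^*,\xi)\in\WF(m_\sigma)$.

Now let $\pi\ne\sigma$. If some block of $\pi$ is not a union of blocks of $\sigma$, then $(X^*,\xi)\notin\WF(m_\pi)$ by Lemma~\ref{lem:wf}(b). Otherwise some block of $\pi$ contains two roots. Both sit at the origin in $X^*$, so $m_\pi$ vanishes near $X^*$ by (A1), and again $(X^*,\xi)\notin\WF(m_\pi)$. This contradicts $m_\sigma=-\sum_{\pi\ne\sigma}m_\pi$.
\end{proof}

\section{Restoration of Rotational Symmetry}\label{sec:sym}

From now on the particles live in $\R^2$. We define the models in Section~\ref{sec:model} and state the results in Section~\ref{sec:result}. The proofs are in Section~\ref{sec:proof} and the examples in Section~\ref{sec:examples}.

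\subsection{Definition of the Model}\label{sec:model}

A model consists of an interaction, a random potential and an activity $z>0$. The inverse temperature is absorbed into these data.

\subsubsection{The Interaction}

Let $\Omega$ be the space of sets $\eta\subset\R^2$ whose points have mutual distances at least $1$. Every finite set $A\subset\R^2$ carries an energy $\Phi(A)\in(-\infty,\infty]$, with $\Phi(A)=0$ for $|A|\le1$. Let $b(A):=e^{-\Phi(A)}$. On sets of $j$ points we regard $b$ as a symmetric measurable function $b_j$ on $(\R^2)^j$. We assume the following, for some $R\ge1$ and $J\ge2$.
\begin{itemize}
\item[(B1)] $b$ is bounded and translation invariant, and $b(A)=1$ if $\diam A>R$ or $|A|>J$.
\item[(B2)] $b_2(x,y)=0$ if $|x-y|<1$.
\item[(B3)] The total variation of $x_1\mapsto b_j(x_1,\dots,x_j)$ on $\R^2$ is bounded uniformly in $x_2,\dots,x_j$.
\end{itemize}
For a finite set $X$ and a configuration $\eta$ we write
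$$w(X):=\prod_{A\subseteq X}b(A),\qquad w(X|\eta):=\prod_{\substack{A\subseteq X\cup\eta\\A\cap X\ne\emptyset,\ A\cap\eta\ne\emptyset}}b(A).$$

\subsubsection{The Random Potential}

Let $W$ be white noise on $\R^2$ and let $V:=k*W$. We assume the following about the kernel $k:\R^2\to\R$, for some $\delta\in(0,1]$ and $C,c>0$.
\begin{itemize}
\item[(V1)] $k$ extends holomorphically to $\{x+iy:|y|<2\delta\}\subset\mathbb C^2$, and $|k(x+iy)|\le Ce^{-c|x|}$ there.
\item[(V2)] The Fourier transform $\hat k$ has no real zeros.
\end{itemize}
These conditions are preserved if $k$ is multiplied by any $\lambda>0$. They hold for Gaussian kernels. The model is called \emph{isotropic} if $b$ and $k$ are invariant under rotations.

\subsubsection{The Gibbs Measures}

Put $a(x):=ze^{-V(x)}$ and $a(X):=\prod_{x\in X}a(x)$. For a bounded Borel set $\Lambda$ and $\omega\in\Omega$, define a probability measure on $\Omega$ by
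$$\mu_\Lambda^\omega(F):=\frac1{Z_\Lambda^\omega(V)}\sum_{l\ge0}\frac1{l!}\int_{\Lambda^l}F\big(X\cup(\omega\setminus\Lambda)\big)\,a(X)\,w(X)\,w(X|\omega\setminus\Lambda)\,dX .$$
A probability measure $\mu$ on $\Omega$ is a \emph{Gibbs measure} for $V$ if $\mu=\int\mu(d\omega)\,\mu_\Lambda^\omega$ for all such $\Lambda$.

Let $D_r$ be the disc of radius $r$ around the origin. A \emph{local observable} is a bounded measurable function $f$ on $\Omega$ which depends only on $\eta\cap D_s$ for some $s$. Its spatial average is
$$A_rf(\eta):=\frac1{|D_r|}\int_{D_r}f(\eta-x)\,dx .$$

\subsection{The Main Result}\label{sec:result}

\begin{thm}\label{thm:main}
There is a non-random, translation invariant probability measure $\nu$ on $\Omega$ with the following property. For every local observable $f$ and every $\ep>0$ there are $c,r_0>0$ such that for each $r\ge r_0$, outside a set of potentials of probability at most $e^{-cr^2}$,
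$$\mu_{D_r}^\omega\big(|A_rf-\nu(f)|>\ep\big)\le e^{-cr^2}\qquad\text{for all }\omega\in\Omega .$$
If the model is isotropic, then $\nu$ is invariant under rotations.
\end{thm}

The boundary condition may depend on the potential. So the theorem covers all infinite-volume states.

\begin{corol}\label{cor:orient}
Let $f$ be a local observable. For almost every $V$ and every Gibbs measure $\mu$ for $V$, we have $A_rf\to\nu(f)$ $\mu$-almost surely. In particular, let the model be isotropic, let $l\in\Z\setminus\{0\}$, and let $\chi$ be bounded and measurable with bounded support. Then, in the same sense,
$$\lim_{r\to\infty}\frac1{|D_r|}\sum_{x\in\eta\cap D_r}\ \sum_{y\in\eta\setminus\{x\}}\chi(|y-x|)\,e^{il\arg(y-x)}=0 .$$
\end{corol}

In \cite{HMR,Au}, order is measured by the $L^2$-distance of the local deformation from a constant rotation. We also state the result in these terms. Fix $\ell>0$ and the triangular lattice of spacing $\ell$. A \emph{tile} is a triangle with corners in $\eta$ and diameter at most $2\ell$. For a measurable $F:D_r\to\R^{2\times2}$, let $\theta(F)$ be the area fraction of those $x\in D_r$ which lie in a tile that $F(x)$ maps onto a translate of an elementary lattice triangle.

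\begin{corol}\label{cor:tiles}
Let the model be isotropic. There is $C=C(\ell)$ such that the following holds for almost every $V$, every Gibbs measure $\mu$ and $\mu$-almost every $\eta$. For every $\ep\in(0,1)$, all sufficiently large $r$ and all $F$,
$$\theta(F)\le C\ep+\frac1{\ep^2|D_r|}\inf_{O\in\SO(2)}\|F-O\|^2_{L^2(D_r)} .$$
If $F=\nabla v$ with $v\in W^{1,2}(D_r,\R^2)$, then the infimum can be replaced by $C\|\dist(\nabla v,\SO(2))\|^2_{L^2(D_r)}$.
\end{corol}

Thus no map of small average strain carries a substantial part of the tiles to the lattice, however good the local order may be. In this sense there is no dislocation-free phase.

\begin{rem}
Theorem~\ref{thm:main} also excludes first-order transitions. If $\log z$ and the finite values of $\Phi$ are changed by at most $t$ within our class of models, with $R$ and $J$ fixed, then $\mu^\emptyset_{D_r}$ changes by a density which is at most $e^{Ctr^2}$. Hence $\nu(f)$ changes by at most $2\ep$ as soon as $Ct<c$. So $\nu(f)$ is continuous in these parameters for every local observable $f$.
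\end{rem}

\subsection{Proof of the Main Result}\label{sec:proof}

After some elementary estimates in Subsection~\ref{ss:elem}, we perturb the Hamiltonian by a vanishing multiple of a local observable in Subsection~\ref{ss:pert}. The goal is to show that the limit does not feel this perturbation. In Subsection~\ref{ss:analytic} we prove that averaged products of correlation functions belong to the spaces $\A_\pi$. In Subsection~\ref{ss:imryma} we show that averaged free energies do not feel the perturbation; only this step needs dimension two. Subsection~\ref{ss:results} combines the two facts by means of Theorem~\ref{thm:uc}.

Constants may change from line to line. They depend on the model and on the quantities indicated.

\subsubsection{Elementary Estimates}\label{ss:elem}

We call a set \emph{separated} if its points have mutual distances at least $1/2$. If $X$ and $\eta$ are separated, each $x\in X$ lies in a bounded number of subsets of $X\cup\eta$ of diameter at most $R+1$. So there is $\kappa\ge1$ such that
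\begin{equation}\label{eq:kappa}
\text{any product of factors $b(A)$ over distinct sets $A\subseteq X\cup\eta$ meeting $X$ is at most }\kappa^{|X|}.
\end{equation}

Each cell $Q_u:=u+[0,1)^2$, $u\in\Z^2$, contains at most four points of $\eta\in\Omega$. For a function $\varphi$ on $\R^2$ and a probability measure $\mu$ on $\Omega$ put
$$\|\varphi\|_*:=\sum_{u\in\Z^2}\sup_{Q_u}|\varphi|,\qquad \LL_\mu(\varphi):=\log\int\exp\Big(-\sum_{x\in\eta}\varphi(x)\Big)\mu(d\eta).$$
Then $\LL_\mu(0)=0$ and
\begin{equation}\label{eq:lip}
|\LL_\mu(\varphi)-\LL_\mu(\psi)|\le4\|\varphi-\psi\|_* .
\end{equation}

By (V1), $V$ has a version which is holomorphic on the strip $\{|y|<2\delta\}$. Define
$$S(x):=\sup\{|V(x+v+iy)|:|v|\le2,\ |y|\le\delta\}.$$
The mean value property gives $\E S(0)<\infty$. We use Gaussian concentration in the following form \cite{Bo}: if a functional $G$ of the noise satisfies $|G(W+h)-G(W)|\le\lambda\|h\|_2$ for all $h\in L^2(\R^2)$, then $\E e^{p(G-\E G)}\le e^{p^2\lambda^2/2}$ for all real $p$.

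\begin{lem}\label{lem:gauss}
For every finite separated set $X$, every $h\in L^2(\R^2)$ and every $p\ge0$,
$$\sum_{x\in X}\ \sup_{|v|\le2,\,|y|\le\delta}|(k*h)(x+v+iy)|\le C|X|^{1/2}\|h\|_2
\qquad\text{and}\qquad \E\exp\Big(p\sum_{x\in X}S(x)\Big)\le C_p^{|X|}.$$
\end{lem}
\begin{proof}
The first sum is at most $C\int K|h|$ with $K:=\sum_{x\in X}e^{-c|x-\cdot|}$. Since $\|K\|_\infty\le C$ and $\|K\|_1\le C|X|$, we have $\|K\|_2\le C|X|^{1/2}$. This proves the first bound. It shows that $\sum_{x\in X}S(x)$ has Lipschitz constant $C|X|^{1/2}$ as a functional of $W$. Its mean is $|X|\,\E S(0)$, so the second bound follows by concentration.
\end{proof}

For a disc or a square $\Lambda$, let $\Lambda^\circ:=\{x:\dist(x,\Lambda^c)>R\}$. Let $\del\Lambda$ be the set of $u\in\Z^2$ for which $Q_u$ meets $\Lambda\setminus\Lambda^\circ$.

\begin{lem}\label{lem:boundary}
For every bounded measurable $\varphi$ and every $\omega\in\Omega$,
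$$0\le\log Z_\Lambda^\omega(V+\varphi)-\log Z_{\Lambda^\circ}^\emptyset(V+\varphi)\le C\sum_{u\in\del\Lambda}\Big(1+S(u)+\sup_{Q_u}|\varphi|\Big).$$
\end{lem}
\begin{proof}
For the lower bound keep only the configurations without points in $\Lambda\setminus\Lambda^\circ$. For the upper bound, estimate all factors $b(A)$ which involve a point of $\Lambda\setminus\Lambda^\circ$ by \eqref{eq:kappa}, but keep the condition that each cell has at most four points. Integrating out these points gives a factor of at most $\sum_{l=0}^4\big(\kappa z\exp(S(u)+\sup_{Q_u}|\varphi|)\big)^l$ for each $u\in\del\Lambda$.
\end{proof}

\subsubsection{Perturbed Measures}\label{ss:pert}

Let $f$ be a real local observable. For a disc $D$ and $|t|\le1$, let $\mu_{D,t}$ be the probability measure proportional to
$$\exp\Big(t\int_Df(\eta-x)\,dx\Big)\,\mu_D^\emptyset(d\eta).$$
An \emph{admissible sequence} is a sequence of random measures
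$$\mu_n:=\mu_{D_{r_n}+y_n,\,t_n},$$
where $f$ is fixed, $r_n\to\infty$, $t_n\to0$, and $y_n$ is uniformly distributed on $D_{r_n}$ and independent of $W$. From now on $\E$ includes the average over $y_n$.

The perturbation vanishes locally. Indeed, fix a bounded $\Lambda$ and put $\tilde\mu_n:=\int\mu_n(d\omega)\,\mu^\omega_\Lambda$. Changing $\eta$ inside $\Lambda$ changes $\int_Df(\eta-x)\,dx$ by a bounded amount. Hence there are numbers $\ep_n\to0$ such that
\begin{equation}\label{eq:local}
e^{-\ep_n}\tilde\mu_n\le\mu_n\le e^{\ep_n}\tilde\mu_n\qquad\text{on the event }\{\Lambda\subseteq D_{r_n}+y_n\}.
\end{equation}
This event is independent of $W$, and its probability tends to $1$.

Let $\rho_\mu(X)$ denote the correlation functions of $\mu$, that is, the densities of its factorial moment measures. By \eqref{eq:kappa},
\begin{equation}\label{eq:ruelle}
\rho_{\mu_n}(X)\le\prod_{x\in X}C_f\,e^{S(x)},
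\end{equation}
and the same holds for $\tilde\mu_n$ if $X\subset\Lambda$. For a partition $\pi$ of $\{1,\dots,N\}$ we define, with $X_B:=(x_p)_{p\in B}$,
$$M_{n,\pi}(X):=\E\prod_{B\in\pi}\rho_{\mu_n}(X_B).$$
By H\"older's inequality and Lemma~\ref{lem:gauss}, these functions are bounded uniformly in $n$. So every subsequence has a further subsequence along which they converge weak-$*$ in $L^\infty$ for all $N$ and $\pi$.

\subsubsection{Analyticity of the Correlation Functions}\label{ss:analytic}

If a group of particles is translated, the derivative of its correlation function is given by the forces from the other particles. These particles then join the group. We iterate this identity, which is the equilibrium BBGKY hierarchy, and count the terms as in Lanford's work \cite{Lan}.

\begin{lem}\label{lem:analytic}
Every weak-$*$ limit point $M_\pi$ of $(M_{n,\pi})_n$ belongs to $\A_\pi$.
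\end{lem}
\begin{proof}
Property (A1) follows from the hard core. For (A2) fix $e$, an order $j_0$ and a radius $s$, and let $\Lambda:=D_{s+(j_0+1)(R+1)}$. We write $\D$ for the derivative under joint translation of all arguments of a function in the direction $e$.

\emph{Step 1: Smoothing.} We convolve each $b_j$ in every variable with a smooth probability density supported in $D_\gamma$, where $\gamma<1/4$. The new factors are smooth. They satisfy (B1) with range $R+1/2$, and (B3) with the same bound. The pair factor vanishes at distances up to $1/2$. In Steps 2 and 3 we use these factors, and $\mu$ is any random mixture of the corresponding measures $\mu_\Lambda^\omega$. It is carried by separated configurations. The constants below do not depend on $\gamma$, $s$, $j_0$ or the mixture.

\emph{Step 2: The hierarchy.} The definition of $\mu^\omega_\Lambda$ gives
\begin{equation}\label{eq:gnz}
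\int\sum_{\substack{Z\subseteq\eta\cap\Lambda\\|Z|=l}}F(Z,\eta\setminus Z)\,\mu(d\eta)=\frac1{l!}\int_{\Lambda^l}a(Z)w(Z)\int F(Z,\eta)\,w(Z|\eta)\,\mu(d\eta)\,dZ .
\end{equation}
In particular, for $X\subset\Lambda$,
$$\rho_\mu(X)=a(X)w(X)Y(X),\qquad\text{where}\quad Y(X):=\int w(X|\eta)\,\mu(d\eta).$$
Let $X$ be separated, and let its $(R+1)$-neighbourhood lie in $\Lambda$. In $\D Y(X)$ the derivative falls on one factor $b(I\cup Z)$ with non-empty sets $I\subseteq X$ and $Z\subseteq\eta\cap\Lambda$. We apply \eqref{eq:gnz} to the sum over $Z$. The factors which then involve points of $\eta$ combine to $w(X\cup Z|\eta)$. Therefore
\begin{equation}\label{eq:hier}
\D Y(X)=\sum_{\emptyset\ne I\subseteq X}\ \sum_{l=1}^{J-1}\int_{(\R^2)^l}K_I(X,Z)\,a(Z)\,Y(X\cup Z)\,dZ,
\end{equation}
where
$$K_I(X,Z):=\frac1{l!}\,\del_{I,e}b(I\cup Z)\prod_{\substack{A\subseteq X\cup Z\\A\cap Z\ne\emptyset,\ A\ne I\cup Z}}b(A).$$

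We note three properties of this kernel. First, it is invariant under joint translations of $X$ and $Z$. So a further derivative $\D$ passes through the integral in \eqref{eq:hier} and acts on all points of $X\cup Z$. Second, $K_I(X,Z)=0$ unless $X\cup Z$ is separated and $\diam(I\cup Z)\le R+1$. Third,
\begin{equation}\label{eq:kernel}
\sum_{I,l}\int|K_I(X,Z)|\,dZ\le C_0|X| .
\end{equation}
Indeed, only $C|X|$ sets $I$ contribute, and the product is at most $\kappa^J$. By translation invariance $\del_{I,e}b(I\cup Z)=-\del_{Z,e}b(I\cup Z)$, and the integral of its modulus over $Z$ is bounded by (B3).

\emph{Step 3: Iteration.} For a separated $X=(x_1,\dots,x_l)$ and $\alpha\in\mathbb N_0^l$ put
$$T(X,\alpha):=Y(X)\prod_{i=1}^l(e\cdot\nabla)^{\alpha_i}a(x_i),\qquad h:=l+|\alpha| .$$
Cauchy's estimate gives $|(e\cdot\nabla)^{\alpha_i}a(x_i)|\le\alpha_i!\,\delta^{-\alpha_i}ze^{S(x_i)}$. Let $\|\cdot\|$ be the $L^2$-norm with respect to $\E$. By \eqref{eq:kappa} and Lemma~\ref{lem:gauss}, $\|T(X,\alpha)\|\le C_1^h\alpha!$ for some $C_1\ge1$. We claim that, with $C_2:=(1+C_0)C_1^J$,
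\begin{equation}\label{eq:induction}
\|\D^jT(X,\alpha)\|\le C_1^h\,\alpha!\;C_2^j\prod_{i=0}^{j-1}(h+iJ)
\end{equation}
whenever the $j(R+1)$-neighbourhood of $X$ lies in $\Lambda$.

The case $j=0$ has just been shown. By \eqref{eq:hier}, $\D T(X,\alpha)$ is the sum of the terms $T(X,\alpha+1_i)$, $1\le i\le l$, and of the integrals of $K_I(X,Z)\,T(X\cup Z,(\alpha,0))$. In each of them $h$ has increased by at most $J$. We apply \eqref{eq:induction} for $j-1$. The first group contributes the factor $\sum_i(\alpha+1_i)!=h\,\alpha!$, and the second at most $C_0h\,\alpha!$ by \eqref{eq:kernel}. This proves \eqref{eq:induction} for $j$.

The product in \eqref{eq:induction} is at most $(h+J)^jj!$. Moreover, $w(X)$ is translation invariant, is at most $\kappa^{|X|}$, and vanishes unless $X$ is separated. Thus $\|\D^{j_0}\rho_\mu(X)\|\le C_N^{j_0+1}j_0!$ for all $X\subset D_s$ with at most $N$ points. Let $B\in\pi$ and $\chi\in C_c^\infty((D_s)^N)$. We integrate by parts, use the Cauchy--Schwarz inequality, and bound the other blocks as in \eqref{eq:ruelle}. This gives
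\begin{equation}\label{eq:tested}
\Big|\int\del_{B,e}^{\,j_0}\chi(X)\;\E\prod_{B'\in\pi}\rho_\mu(X_{B'})\,dX\Big|\le C_N^{j_0+1}j_0!\,\|\chi\|_1 .
\end{equation}

\emph{Step 4: Limits.} Take $\mu=\int\mu_n(d\omega)\,\mu^\omega_\Lambda$, with the smoothed factors in $\mu_\Lambda^\omega$. As $\gamma\to0$, the smoothed factors converge boundedly and almost everywhere. Since $\mu_n$ has a density, the weights converge for $\mu_n$-almost every $\omega$ and almost every configuration in $\Lambda$. By dominated convergence, \eqref{eq:tested} holds for $\tilde\mu_n$. By \eqref{eq:local} and \eqref{eq:ruelle}, replacing $\tilde\mu_n$ by $\mu_n$ changes the left-hand side by $o(1)$ as $n\to\infty$. So the same bound holds for $M_\pi$. Since $s$ and $j_0$ were arbitrary, (A2) follows.
\end{proof}

\subsubsection{The Imry--Ma Argument}\label{ss:imryma}

We use the mechanism of \cite{AW,DHP}: a boundary condition can change the free energy of a square of side $L$ only by $O(L)$, and the disorder produces changes of the same order with an arbitrarily large constant. We implement it by adding a fixed bump to the potential at about $ML$ random sites of the square.

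\begin{lem}\label{lem:imryma}
Let $(\mu_n)$ and $(\mu_n')$ be admissible sequences. Then $\E\LL_{\mu_n}(\varphi)-\E\LL_{\mu'_n}(\varphi)\to0$ for every $\varphi\in C_c(\R^2)$.
\end{lem}
\begin{proof}
Let $\mathcal C$ be the separable Banach space of continuous functions with finite norm $\|\cdot\|_*$. For $\varphi\in\mathcal C$ put
$$G_n^\varphi:=\E\big[\LL_{\mu_n}(\varphi)-\LL_{\mu_n'}(\varphi)\,\big|\,W\big].$$
By \eqref{eq:lip} and a diagonal argument, every subsequence has a further subsequence along which $G_n^\varphi\to G^\varphi$ weakly in $L^2$ for all $\varphi\in\mathcal C$. We have $|G^\varphi|\le8\|\varphi\|_*$, and $\Delta(\varphi):=\E G^\varphi$ is continuous on $\mathcal C$. It suffices to show $\Delta=0$. We first record three properties.

(i) For $u\in\Z^2$ let $\psi_u:=\psi(\cdot-u)$. Shifting the centre $y_n$ by $u$ changes its law by $o(1)$ in total variation. Hence $G^{\psi_u}$ is the translate of $G^\psi$ by $u$. Let $\Lambda:=[0,L)^2$ with integer $L$. White noise is ergodic, so the mean ergodic theorem gives
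$$\bar G_L:=L^{-2}\sum_{u\in\Lambda\cap\Z^2}G^{\psi_u}\longrightarrow\Delta(\psi)\quad\text{in $L^2$ as }L\to\infty .$$

(ii) Let $g$ be a Schwartz function and $\varphi=k*g$. Replacing $W$ by $W+g$ tilts $\mu_n$ by $\exp(-\sum_{x\in\eta}\varphi(x))$. So $\LL_{\mu_n}(\varphi+\psi)-\LL_{\mu_n}(\varphi)$ equals $\LL_{\mu_n}(\psi)$ evaluated at the noise $W+g$, and likewise for $\mu_n'$. The Cameron--Martin formula and the weak convergence give
$$\Delta(\varphi+\psi)-\Delta(\varphi)=\E\big[\mathcal E(g)\,G^\psi\big],\qquad\text{where}\quad\mathcal E(g):=e^{W(g)-\|g\|_2^2/2}.$$

(iii) Let $\Gamma:=\del\Lambda\cup(\Z^2\setminus\Lambda)$. Then, with $C$ independent of $L$ and $\varphi$,
$$|\Delta(\varphi)|\le CL+C\sum_{u\in\Gamma}\sup_{Q_u}|\varphi| .$$
Indeed, by \eqref{eq:lip} we may replace $\varphi$ by $\varphi1_\Lambda$. By \eqref{eq:local} we may replace $\mu_n$ by $\tilde\mu_n$ as $n\to\infty$. Now $\exp\LL_{\tilde\mu_n}(\varphi1_\Lambda)$ is an average of the ratios $Z^\omega_\Lambda(V+\varphi)/Z^\omega_\Lambda(V)$. Lemma~\ref{lem:boundary} compares each of them with $Z^\emptyset_{\Lambda^\circ}(V+\varphi)/Z^\emptyset_{\Lambda^\circ}(V)$. This ratio is the same for $\mu'_n$. Taking expectations gives the claim, because $|\del\Lambda|\le CL$.

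Now let $\psi$ be real with $\hat\psi\in C_c^\infty$. Such functions are dense in $\mathcal C$. By (V1) and (V2), $\hat k$ is smooth and has no zeros, so $\psi=k*g$ for a Schwartz function $g$. Let $\xi$ be a random subset of $\Lambda\cap\Z^2$ which contains each site independently with probability $q$. We denote its expectation by $\mathbf E_q$ and put
$$\psi_\xi:=\sum_{u\in\xi}\psi_u,\qquad g_\xi:=\sum_{u\in\xi}g_u,\qquad H(q):=\mathbf E_q\Delta(\psi_\xi),\qquad U_q:=\mathbf E_q\,\mathcal E(g_\xi).$$
Fix $M>0$ and let $q\le M/L\le1$.

We have $\E U_q=1$, and we claim that $\E U_q^2$ is bounded uniformly in $L$ and $q$. Let $\xi'$ be an independent copy of $\xi$, so that $\E U_q^2=\mathbf E_q\exp\langle g_\xi,g_{\xi'}\rangle$. Put $\beta:=\sum_{u\in\Z^2}|\langle g,g_u\rangle|<\infty$ and $\beta':=\beta e^\beta$. The numbers $h_u:=|\langle g_u,g_{\xi'}\rangle|$ satisfy $h_u\le\beta$ and $\sum_uh_u\le\beta|\xi'|$. Averaging first over $\xi$ and then over $\xi'$ yields
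$$\E U_q^2\le\mathbf E_q\prod_u\big(1+q(e^{h_u}-1)\big)\le\mathbf E_q\,e^{q\beta'|\xi'|}\le\exp\big(L^2q(e^{q\beta'}-1)\big)\le\exp\big(M^2\beta'e^{\beta'}\big).$$

Differentiating in $q$ and using (ii), we obtain
$$H'(q)=\sum_{u\in\Lambda\cap\Z^2}\mathbf E_q\,\E\big[\mathcal E(g_{\xi\setminus\{u\}})\,G^{\psi_u}\big]=L^2\big(\E[U_q\bar G_L]+O(q)\big),$$
since $\xi\setminus\{u\}=\xi$ with probability $1-q$. By (i) and the Cauchy--Schwarz inequality, $\E[U_q\bar G_L]\to\Delta(\psi)$ as $L\to\infty$, uniformly in $q\le M/L$. As $H(0)=0$, it follows that
$$H(M/L)=ML\big(\Delta(\psi)+o(1)\big).$$

On the other hand, for each $v\in\Z^2$ there are at most $C(1+|v|)L$ sites $u\in\Lambda\cap\Z^2$ with $u+v\in\Gamma$. So (iii) gives
$$|H(M/L)|\le CL+C\,\frac ML\sum_{v\in\Z^2}(1+|v|)L\sup_{Q_v}|\psi|\le CL+C_\psi M .$$
Letting $L\to\infty$ we get $M|\Delta(\psi)|\le C$. Since $C$ does not depend on $M$, we conclude $\Delta(\psi)=0$. By density, $\Delta=0$.
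\end{proof}

\subsubsection{Results}\label{ss:results}

\begin{lem}\label{lem:limit}
There is a translation invariant probability measure $\nu$ on $\Omega$ such that $\E\mu_n(f')\to\nu(f')$ for every admissible sequence and every local observable $f'$. If the model is isotropic, $\nu$ is rotation invariant.
\end{lem}
\begin{proof}
Take two admissible sequences and weak-$*$ limit points $M_\pi$ and $M'_\pi$. After passing to subsequences, which are again admissible, we may assume that these are limits.

Let $\psi\in C_c(\R^2)$ be real. For complex $\zeta$ in a small disc depending only on $\psi$, the product $\prod_{x\in\eta}(1+\zeta\psi(x))$ is within $1/2$ of $1$ on $\Omega$. So for every $\mu$ the logarithm of its expectation is holomorphic in $\zeta$ and bounded by $1$. Its Taylor series is
$$\log\int\prod_{x\in\eta}(1+\zeta\psi(x))\,\mu(d\eta)=\sum_{N\ge1}\frac{\zeta^N}{N!}\int\psi^{\otimes N}(X)\sum_\pi c_\pi\prod_{B\in\pi}\rho_\mu(X_B)\,dX,$$
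where $c_\pi:=(-1)^{|\pi|-1}(|\pi|-1)!$. For real $\zeta$ the left-hand side is $\LL_\mu(-\log(1+\zeta\psi))$. By Lemma~\ref{lem:imryma}, the difference of its expectations for $\mu_n$ and $\mu_n'$ tends to zero. By Vitali's theorem, so do the Taylor coefficients of this difference. Hence the symmetric function $\sum_\pi c_\pi(M_\pi-M'_\pi)$ integrates to zero against every $\psi^{\otimes N}$. By polarisation,
$$\sum_\pi c_\pi(M_\pi-M_\pi')=0 .$$
Each summand lies in $\A_\pi$ by Lemma~\ref{lem:analytic}, and $c_\pi\ne0$. Theorem~\ref{thm:uc} therefore yields $M_\pi=M'_\pi$ for all $\pi$.

For the partition with one block, this says that the correlation functions of $\E\mu_n$ converge weak-$*$ to limits which do not depend on the admissible sequence. By inclusion--exclusion, a local observable can be written as $f'(\eta)=\sum_{A\subseteq\eta\cap D_s}\tilde f(A)$. Here $\tilde f$ is bounded, and $|A|$ is bounded by the hard core. So $\E\mu_n(f')$ converges too. The limiting laws in the discs $D_s$ have densities and are consistent, so they define a probability measure $\nu$. It is translation invariant because the centres $y_n$ are uniform in growing discs. If the model is isotropic, choose $t_n=0$. Then every $\E\mu_n$ is rotation invariant, and so is $\nu$.
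\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Fix a real $f$ and $\ep>0$, and put
$$\Psi_r^\omega(t):=\log\mu^\omega_{D_r}\big(e^{t|D_r|A_rf}\big).$$
Let $y$ be uniform on $D_r$. By stationarity of the noise,
$$\frac1{|D_r|}\frac{d}{dt}\E\Psi_r^\emptyset(t)=\E\mu_{D_r,t}(A_rf)=\E\mu_{D_r+y,t}(f).$$
Lemma~\ref{lem:limit} holds for all sequences $r_n\to\infty$ and $t_n\to0$. So there is $t_0\in(0,1]$ such that the right-hand side is at most $\nu(f)+\ep$ for all $t\in[0,t_0]$ and all large $r$. Thus $\E\Psi_r^\emptyset(t_0)\le t_0|D_r|(\nu(f)+\ep)$.

By the first part of Lemma~\ref{lem:gauss}, $\Psi_r^\emptyset(t_0)$ has Lipschitz constant $Cr$ as a functional of $W$. Hence it exceeds its mean by $\ep t_0|D_r|$ with probability at most $e^{-cr^2}$.

Deleting the points outside $D_r^\circ$ changes $|D_r|A_rf$ by at most $C_fr$. So the proof of Lemma~\ref{lem:boundary} also applies with the additional weight $e^{t_0|D_r|A_rf}$, and gives
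$$|\Psi_r^\omega(t_0)-\Psi_r^\emptyset(t_0)|\le C_fr+C\sum_{u\in\del D_r}S(u)\qquad\text{for all }\omega .$$
By the second part of Lemma~\ref{lem:gauss}, the right-hand side exceeds $\ep t_0|D_r|$ with probability at most $e^{-cr^2}$ for large $r$.

Outside these two events, $\Psi_r^\omega(t_0)\le t_0|D_r|(\nu(f)+3\ep)$ for all $\omega$. Markov's inequality gives
$$\mu^\omega_{D_r}\big(A_rf>\nu(f)+4\ep\big)\le e^{-\ep t_0|D_r|}.$$
Applying this also to $-f$ and renaming $\ep$ and $c$ finishes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:orient}]
By the Borel--Cantelli lemma, for almost every $V$ the bound of Theorem~\ref{thm:main} holds for every rational $\ep>0$ and all large integers $r$. A Gibbs measure is a mixture of the measures $\mu^\omega_{D_r}$, so it obeys the same bound. A second application of the Borel--Cantelli lemma gives convergence along the integers. This suffices, since $|A_rf-A_{\lfloor r\rfloor}f|\le C_f/r$.

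For the last claim let $f$ be the displayed expression with $r=1$. Its average $A_rf$ differs from the displayed expression by $O(1/r)$. A rotation by the angle $\alpha$ multiplies $f$ by $e^{il\alpha}$, so $\nu(f)=0$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tiles}]
It is enough to treat rational $\ep$. For $O\in\SO(2)$, let $f_O$ be the indicator of the following event: the origin lies in a tile which has an edge vector $v$ such that $Ov$ is within $4\ell\ep$ of one of the six shortest lattice vectors. Only a bounded number of tiles contain the origin, and each edge qualifies for a set of rotations of Haar measure at most $C\ep$. By rotation invariance, $\nu(f_O)$ does not depend on $O$. Averaging over $O$ gives $\nu(f_O)\le C\ep$.

Choose a finite $\ep$-net $(O_i)$ in $\SO(2)$. By Corollary~\ref{cor:orient}, $A_rf_{O_i}\le2C\ep$ for all $i$ and all large $r$. Given $O$, pick $i$ with $|O-O_i|\le\ep$. If $x$ is counted in $\theta(F)$ and $|F(x)-O|\le\ep$, then $f_{O_i}(\eta-x)=1$. The points with $|F(x)-O|>\ep$ are estimated by Chebyshev's inequality. This proves the first claim.

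The second follows from the rigidity estimate of Friesecke, James and M\"uller \cite[Theorem~3.1]{FJM}. It states that $\inf_O\|\nabla v-O\|_{L^2(D_r)}\le C\|\dist(\nabla v,\SO(2))\|_{L^2(D_r)}$, and by scaling $C$ does not depend on $r$.
\end{proof}

\subsection{Some Concrete Models}\label{sec:examples}

In both examples we take $k(x)=\lambda e^{-|x|^2}$ with an arbitrary $\lambda>0$.

\subsubsection{Hard Discs and Pair Potentials}

Let $b_2(x,y)=1_{\{|x-y|\ge1\}}e^{-\beta\phi(|x-y|)}$ and $J=2$, where $\phi$ has bounded variation and bounded support. Then (B1)--(B3) hold. This covers hard discs ($\phi=0$), square wells and shoulders, and truncated Lennard-Jones or Yukawa potentials with a hard core. For all $z$, $\beta$ and $\lambda$, the hexatic order parameter ($l=6$ in Corollary~\ref{cor:orient}) vanishes in every Gibbs state, almost surely.

\subsubsection{Triangular Crystal with Surface Tension}

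The following is a finite-range relative of the models in \cite{HMR,Au}, with a hard core. Fix $\ell>1$, $\alpha\in(0,\ell-1)$ and a Lipschitz function $\phi$. Call a triangle \emph{regular} if its sides $s_1,s_2,s_3$ are within $\alpha$ of $\ell$, and give it the energy $\frac12\sum_i\phi(s_i)$. Give the energy $\sigma$ to every point which is a corner of fewer than six regular triangles, and multiply all energies by $\beta$.

By inclusion--exclusion, the total energy is a sum of terms $\Phi(A)$ of finite range. The one-body term is absorbed into $z$, and sets violating the hard core are irrelevant, which gives a bound $J$. As a function of one point, each $b_j$ is Lipschitz on the cells cut out by a bounded number of circles. So (B1)--(B3) hold. By Corollary~\ref{cor:tiles}, this crystal is not close to a single rotation of the triangular lattice, however large the surface tension $\sigma$ and the inverse temperature $\beta$ are chosen.

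\end{document}
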